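\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\pa}{\partial}
\newcommand{\pt}{\partial_t}
\newcommand{\les}{\lesssim}
\newcommand{\ep}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\one}{\mathbf{1}}
\def\<{\langle}\def\>{\rangle}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}{Corollary}
\theoremstyle{remark}
\newtheorem{rem}{Remark}

\title[Global existence without the null condition]{Global existence without the null condition on nontrapping asymptotically Euclidean manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $\delta>0$ we construct a nontrapping metric on $\R^3$, arbitrarily close to the flat one and differing from it by $O(|x|^{-1+\delta})$, on which all symmetric quasilinear wave systems with quadratic derivative nonlinearities have global solutions for small, compactly supported data. No null condition is assumed. Thus John's blow up theorem, which is the critical case of the Glassey conjecture, fails on this manifold, although the local energy estimates hold. The exponent $-1$ is sharp. As an application, an arbitrarily small static potential force can prevent shock formation for all small irrotational disturbances of a three dimensional isentropic gas.
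\end{abstract}

\maketitle

\section{Introduction}

Our aim is to show that the blow up of small solutions to quadratic wave equations in three space dimensions can be removed by an arbitrarily small, time independent perturbation of the metric. The perturbed manifold is nontrapping and asymptotically Euclidean, and it satisfies the same local energy estimates as $\R^3$. Nevertheless, small solutions on it are global and scatter, with no structural condition on the quadratic terms. In particular, the blow up half of the Glassey conjecture is false there.

We first describe the equations. For a smooth function $m(x)>-1$ on $\R^3$ and a constant $b\in\R$, let
\begin{equation}\label{P}
P=\pt^2-(1+m)\Delta-b\,\nabla m\cdot\nabla .
\end{equation}
If $b=0$, this is the wave operator with speed $\sqrt{1+m}$. If $b=-1/2$, it is $\Box_g=\pt^2-\Delta_g$ for the metric $g=(1+m)^{-1}dx^2$. We consider the following systems for a vector valued function $u$:
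\begin{equation}\label{pde}
\begin{cases}
Pu=Q(u):=G^{\alpha\beta}(\bm,\pa u)\pa_\alpha\pa_\beta u+F(\bm,\pa u),\\
u(0)=u_0,\quad \pt u(0)=u_1 .
\end{cases}
\end{equation}
Here $\bm=(m,\nabla m)$, $\pa=(\pt,\nabla)$, and Greek indices are summed from $0$ to $3$. The functions $G^{\alpha\beta}$ and $F$ are smooth near $\{|\bm|\le1/2\}\times\{0\}$, and
\begin{equation}\tag{H}\label{H}
G^{\alpha\beta}=G^{\beta\alpha}=(G^{\alpha\beta})^T,\quad G^{00}=0,\quad G^{\alpha\beta}(\bm,0)=0,\quad F(\bm,p)=O(|p|^2).
\end{equation}
A scalar equation such as $Pu=u_tu_{tt}$ takes this form after solving for $u_{tt}$.

Let us recall what is known when $m=0$. Small solutions exist almost globally (John--Klainerman \cite{JK}), and globally under the null condition (Klainerman \cite{Kl}, Christodoulou \cite{Ch}). Without it, they blow up in general. This was proved by John \cite{John} for $\Box u=u_t^2$ and $\Box u=u_tu_{tt}$, and by Sideris \cite{Si} for compressible fluids. In the quasilinear case the mechanism is the formation of shocks; see Alinhac \cite{Al} and Christodoulou--Miao \cite{CM}.

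The Glassey conjecture asserts that $\Box u=|u_t|^p$ on $\R^{1+n}$ has global small solutions exactly when $p>1+2/(n-1)$. John's first example is its critical case for $n=3$. For the existence half see \cite{HT,Tz,HWY}, and for the blow up half see Zhou \cite{Zh}. In \cite{W1,W2}, Wang derived the three dimensional existence half from local energy estimates, on asymptotically Euclidean manifolds and in exterior domains, together with almost global existence for $p=2$. Blow up for $p\le2$ was extended to compact perturbations by Zhou--Han \cite{ZH}, and to radial long range plus exponentially decaying perturbations by Liu--Wang \cite{LW}. These results support the expectation, stated in \cite{LW}, that nontrapping asymptotically flat manifolds have the Euclidean critical power.

The null condition is known to be unnecessary when the linear equation has a mass or a damping term, as for the Euler--Poisson and damped Euler equations \cite{Guo,STW}. It is also unnecessary when the volume grows exponentially, as on hyperbolic space (Dai--Wang \cite{DW}). On Minkowski space, special classes of global solutions to equations violating it are constructed in \cite{Yu,ASY}. We know of no earlier example of a static, asymptotically Euclidean three dimensional background on which it can be dropped.

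Our main result is the following. The energy and local energy norm $X$ and the norm $Y$ for the forcing term are defined in \eqref{XY}.

\begin{thm}\label{main}
Let $b\in\R$ and $0<\delta<1/10$. There exist $m\in C^\infty(\R^3)$ and an integer $k$ with the following properties.
\begin{enumerate}
\item[(a)] For all $\alpha$, with constants satisfying $C_\alpha\le\delta$ when $|\alpha|\le1/\delta$,
\begin{equation}\label{decay}
|\nabla^\alpha m(x)|\le C_\alpha\<x\>^{-1+\delta-(1/2-\delta)|\alpha|}.
\end{equation}
\item[(b)] The operator $P$ is nontrapping, and $\|v\|_X\les\|\pa v(0)\|_{L^2}+\|Pv\|_Y$.
\item[(c)] For any $G,F$ satisfying \eqref{H} and any $\rho>0$, there is $\ep_0>0$ such that \eqref{pde} has a unique solution $u\in C^\infty([0,\infty)\times\R^3)$ whenever the data are smooth, supported in $\{|x|\le\rho\}$, and
$$\|u_0\|_{H^{k+1}}+\|u_1\|_{H^k}\le\ep_0 .$$
Moreover $\|u\|_X<\infty$, and there is a solution of $Pu_+=0$ such that $\|\pa(u-u_+)(t)\|_{L^2}\to0$ as $t\to\infty$.
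\end{enumerate}
\end{thm}

The function $m$ does not depend on the nonlinearity or on the data. The choice $b=-1/2$ gives the first corollary.

\begin{coro}
There are nontrapping metrics $g$ on $\R^3$, arbitrarily close to the flat metric $g_0$ in $C^\infty_b$, with $g-g_0=O(|x|^{-1+\delta})$ and curvature $O(|x|^{-2+3\delta})$, for which the local energy estimates hold and each of the equations
$$\Box_gu=u_t^2,\qquad \Box_gu=|\nabla u|_g^2,\qquad\Box_gu=u_tu_{tt}$$
has global smooth solutions for all small data in the sense of Theorem \ref{main}(c).
\end{coro}

The second corollary concerns a gas in flat space under an external potential force:
\begin{equation}\label{euler}
\pt\varrho+\nabla\cdot(\varrho v)=0,\qquad \pt v+v\cdot\nabla v+\varrho^{\gamma-2}\nabla\varrho=-\nabla\Phi .
\end{equation}

\begin{coro}\label{coreuler}
Let $\gamma>1$, and let $m$ be given by Theorem \ref{main} with $b=1/(\gamma-1)$. Put $\Phi=-bm$ and $\bar\varrho=(1+m)^b$, so that $(\bar\varrho,0)$ is an equilibrium of \eqref{euler}. For each $\rho>0$, all smooth irrotational data for which $(\varrho-\bar\varrho,v)$ is supported in $\{|x|\le\rho\}$ and is small enough in $H^k$ give global smooth solutions.
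\end{coro}

The exponent $-1$ in \eqref{decay} cannot be lowered, whatever is assumed about the higher derivatives.

\begin{thm}\label{blow}
Let $b\in\R$, and let $m>-1$ be smooth with $|m|+|\nabla m|\les\<x\>^{-1-\delta}$ for some $\delta>0$. Let $0\le u_1\in C_0^\infty$ be nontrivial. Then for small $\ep>0$, the smooth solution of $Pu=u_t^2$ with data $(0,\ep u_1)$ has lifespan at most $\exp(C/\ep)$.
\end{thm}

\begin{rem}
The medium in Theorem \ref{main} is specially constructed. It does not satisfy the symbol type hypotheses of \cite{W2,LW}, under which every derivative gains a full power of $|x|$, so there is no conflict with those papers. The theorem shows that nontrapping, smallness and local energy decay do not suffice for blow up at the critical power. We make no claim for $p<2$.
\end{rem}

We now explain the proof. The function $m$ is supported in a sparse sequence of thin spherical shells, and it oscillates in the angular variable. An outgoing wave travels along these oscillations. To leading order, crossing a shell applies an Airy group $e^{\tau\pa_s^3}$, where $s=t-|x|$, to its radiation field. This lowers the amplitude by a power of the radius of the shell. The lifespan is exponential in the inverse amplitude, so the solution survives until the next shell, where the process repeats.

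The linear effect behind this is known in homogenization theory. Effective dispersion in periodic media goes back to Santosa--Symes \cite{SS}. For propagation along layers of varying speed, it was derived by Quezada de Luna--Ketcheson \cite{QK}, who also observed numerically that it can suppress shocks \cite{KQ1,KQ2}. The difficulty in using it here is that it requires angular frequencies above $R^{1/2}$ at radius $R$. The rotation fields are then far from commuting with $P$, and the vector field method alone gives no useful pointwise bound. We use that method, in the local energy form of \cite{KSS,MS1,W2}, with rescaled rotations and only to control high derivatives. The amplitude is controlled separately. Near the light cone we compare $u$ with a nonlinear two scale expansion of very high order. Behind the cone we use an estimate with a single unscaled rotation.

Section \ref{s2} collects Sobolev type estimates. In Section \ref{s3} we construct $m$ and prove the local energy estimates. Section \ref{s4} describes the passage of a wave through one shell. Theorem \ref{main} and Corollary \ref{coreuler} are proved in Section \ref{s5}, and Theorem \ref{blow} in Section \ref{s6}.

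\subsection{Notations}

\noindent$\bullet$ We write $x=r\om$ with $\om\in\Sp^2$, $\<r\>=(1+r^2)^{1/2}$, $s=t-r$ and $\pa_+=\pt+\pa_r$. The norm of $L^2(\R^3)$ is $\|\cdot\|$.

\noindent$\bullet$ $\Omega$ denotes the fields $x_i\pa_l-x_l\pa_i$, and $S=t\pt+r\pa_r$. For $\Lambda\ge1$, we set $Z=(\nabla,\Lambda^{-1}\Omega)$. The symbol $Z^I$ is a product of $|I|$ such fields, and $\|Z^{\le n}f\|=\sum_{|I|\le n}\|Z^If\|$.

\noindent$\bullet$ $\chi$ is a smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.

\noindent$\bullet$ $\mathcal A_0=\{r\le1\}$ and $\mathcal A_l=\{2^{l-1}\le r\le2^l\}$ for $l\ge1$. The set $\mathcal A_l'$ is the union of $\mathcal A_l$ and its neighbors. On a given time interval,
\begin{equation}\label{XY}
\begin{aligned}
\|v\|_X&=\|\pa v\|_{L^\infty L^2}+\sup_l2^{-l/2}\|(\pa v,v/\<r\>)\|_{L^2L^2(\mathcal A_l)},\\
\|f\|_Y&=\inf_{f=f_1+f_2}\Big(\sum_l2^{l/2}\|f_1\|_{L^2L^2(\mathcal A_l)}+\|f_2\|_{L^1L^2}\Big).
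\end{aligned}
\end{equation}

\noindent$\bullet$ For a coefficient $a(t,x)$, we put
$$[a]=\inf_{|a|\le a_1+a_2}\Big(\sum_l2^l\|a_1\|_{L^\infty L^\infty(\mathcal A_l)}+\|a_2\|_{L^1L^\infty}\Big),$$
so that $\|a\,\pa v\|_Y\les[a]\,\|v\|_X$.

\section{Sobolev-type estimates}\label{s2}

In this section $f\in C_0^\infty(\R^3)$, and all constants are independent of $\Lambda\ge1$. Integration in $r$ gives the trace estimate
\begin{equation}\label{trace}
r^2\|f(r\,\cdot)\|^2_{L^2(\Sp^2)}\le2\|f\|\,\|\pa_rf\| .
\end{equation}
By Sobolev embedding on $\Sp^2$ and on the unit ball, it follows that
\begin{equation}\label{sob}
r|f|\les\|\Omega^{\le2}f\|^{1/2}\|\pa_r\Omega^{\le2}f\|^{1/2},\qquad \<r\>|f|\les\Lambda^2\|Z^{\le3}f\| .
\end{equation}
The fields $Z$ are divergence free. Repeated integration by parts therefore gives
\begin{equation}\label{interp}
\|Z^If\|\les\|f\|^{1-|I|/n}\|Z^{\le n}f\|^{|I|/n},\qquad|I|\le n .
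\end{equation}
We also need a version of Moser's inequality.

\begin{lem}\label{moser}
If $|I_1|+\dots+|I_p|\le n$, then
$$\big\||Z^{I_1}f|\cdots|Z^{I_p}f|\big\|_{L^2(\mathcal A_l)}\les\|f\|_{L^\infty(\mathcal A_l')}^{p-1}\|Z^{\le n}f\|_{L^2(\mathcal A_l')} .$$
\end{lem}
\begin{proof}
We may assume that $\sum|I_i|=n\ge1$. After multiplication by a radial cutoff, we may also assume that $f$ is supported in $\mathcal A_l'$. Put $M_i=\max_{|I|=i}\|Z^If\|_{L^{2n/i}}$. For a single field $Z$ and $\theta\ge2$, integration by parts gives
$$\int|Zw|^\theta\les\int|w||Zw|^{\theta-2}|Z^2w| .$$
Hence $M_i^2\les M_{i-1}M_{i+1}$, and so $M_i\les M_0^{1-i/n}M_n^{i/n}$. The result follows from H\"older's inequality.
\end{proof}

The next lemma will control the solution behind the light cone.

\begin{lem}\label{inner}
Let $R\ge1$, and suppose that
$$R\|\nabla f\|+\|\nabla^2f\|+\|\Omega^{\le1}f\|+R^{-2}\|\nabla^{\le1}\Omega^{\le4}f\|\le M .$$
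Then $\<r\>|f|\les MR^{-1/16}$.
\end{lem}
\begin{proof}
For $r\le1$, use $\|f\|_{L^\infty}\les\|\nabla f\|^{1/2}\|\nabla^2f\|^{1/2}$. For $r\ge1$, note that $\Omega$ commutes with $\pa_r$, so that
$$\|\pa_r\Omega^{\le1}f\|\les\|\pa_rf\|^{3/4}\|\pa_r\Omega^{\le4}f\|^{1/4}\les MR^{-1/4}.$$
By \eqref{trace}, $r\|f(r\,\cdot)\|_{H^1(\Sp^2)}\les MR^{-1/8}$ and $r\|f(r\,\cdot)\|_{H^2(\Sp^2)}\les MR^2$. Interpolation bounds $r\|f(r\,\cdot)\|_{H^{1+1/34}(\Sp^2)}$ by $CMR^{-1/16}$, and this space embeds in $L^\infty(\Sp^2)$.
\end{proof}

\section{Local energy estimates}\label{s3}

\subsection{The medium}
Let $\sigma>0$ be small and $R_0$ large. For $j\ge1$, define
$$R_j=R_{j-1}^{5/\sigma},\qquad q_j=R_j^\sigma=R_{j-1}^5 .$$
When $j$ is fixed we omit it, and we use the subscripts $\pm$ for $j\pm1$. The parameters of the $j$th shell are
\begin{equation}\label{par}
\begin{gathered}
D=q^{40},\qquad h=q^{-100},\qquad B=hR,\qquad L=hB,\\
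\mu=q^{240}R^{-1},\qquad N=q^{170}R^{1/2},\qquad\Lambda=q^{420}R^{1/2}.
\end{gathered}
\end{equation}
They are chosen so that
\begin{equation}\label{rel}
\frac{R^2\mu}{N^2}=h,\qquad h\mu=\frac DB,\qquad D^2h=q^{-20},\qquad\frac{\mu N}{\Lambda}=\frac{q^{-10}}R .
\end{equation}
Here $B$ is the scale of the thickness of the shell, $D$ is the amount of dispersion it produces, and $L$ is the scale in $s$ on which we shall expand the solution.

Fix a nontrivial $\eta\in C_0^\infty((0,1))$ with $\eta\ge0$, and put
\begin{equation}\label{mdef}
\begin{gathered}
a_i(r,\om)=\eta\Big(\frac{r-R}B-i\Big)\chi(4\om_i^2-1),\qquad i=1,2,\\
m_j=\mu\big(a_1\cos(N\om_1)+a_2\cos(N\om_2)\big),\qquad m=\sum_{j\ge1}m_j .
\end{gathered}
\end{equation}
The supports of $a_1$ and $a_2$ are disjoint and lie in $\{R+B<r<R+3B\}$. On the support of $a_i$ we have $|\nabla_\om\om_i|^2=1-\om_i^2\ge1/4$. For every $\om$, at least one of the two angular cutoffs equals $1$.

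The constants are chosen in the following order. In an expression $q^C$, the exponent is always a numerical constant, independent of all parameters, and only finitely many such exponents occur. We first fix $\sigma\le\delta/480$ so that $q^C\le R^{1/100}$ for all of them. Next we fix $k$ large in terms of $\sigma$, and then $R_0$ large in terms of $\delta,\sigma,k,b$. This determines $m$. Given $Q$ and $\rho$, we then consider only sufficiently large $j$. Implicit constants never depend on $j$. Note that $\log R_+\les\log R\les\log q_-$.

Applied to $m_j$, the fields $\nabla$, $\Omega$ and $S$ cost factors of $N/R$, $N$ and $h^{-1}$ respectively. This proves Theorem \ref{main}(a) for large $R_0$. Along the bicharacteristics of $(1+m)|\xi|^2$, we have
$$\frac d{dt}(x\cdot\xi)=(2+2m-x\cdot\nabla m)|\xi|^2\ge|\xi|^2,$$
so $P$ is nontrapping. From now on $Z=Z_j$ is formed with $\Lambda=\Lambda_j$. By \eqref{rel}, for $1\le i\le j$ and $1\le|I|\le k+2$,
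\begin{equation}\label{Zm}
|Z^Im_i|\le C_k\,q_i^{-10}R_i^{-1},\qquad\text{and hence}\qquad\sum_{i\le j}[Z^Im_i]\le C_k'R_0^{-\sigma}.
\end{equation}

\subsection{Local energy estimates with variable coefficients}
We use the following estimate of Metcalfe--Sogge; see \cite{MS1}, and \cite[Section 2]{MS2} for systems. It is obtained from the multipliers $\pt v$ and $(r+2^l)^{-1}\pa_r(rv)$. Let $\Gamma^{\alpha\beta}=\Gamma^{\beta\alpha}$ be symmetric matrices with small $L^\infty$ norm. If $v$ is smooth and compactly supported in $x$, and $\Box v-\Gamma^{\alpha\beta}\pa_\alpha\pa_\beta v=f$ on $[t_0,t_1]$, then
$$\|v\|_X^2\les\|\pa v(t_0)\|^2+\iint\Big(|\pa v|+\frac{|v|}{\<r\>}\Big)\Big(|f|+\Big(|\pa\Gamma|+\frac{|\Gamma|}{\<r\>}\Big)|\pa v|\Big)dx\,dt .$$
The constants do not depend on the number of components. By the Cauchy--Schwarz and Hardy inequalities, we obtain the form that we need.

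\begin{lem}\label{LE}
If $\|\Gamma\|_{L^\infty}+[\,|\pa\Gamma|+|\Gamma|/\<r\>\,]$ is smaller than an absolute constant, then $\|v\|_X\les\|\pa v(t_0)\|+\|f\|_Y$.
\end{lem}

The quantity $\|m\|_{L^\infty}+[\,|\nabla m|+|m|/\<r\>\,]$ tends to zero as $R_0\to\infty$. Thus Lemma \ref{LE} applies to $P$, with the first order term absorbed. This proves Theorem \ref{main}(b).

\subsection{Higher order estimates}
Let $T_j=R_j+B_j/2$. A smooth solution of \eqref{pde} propagates into the region where it vanishes with speed $\sqrt{1+m}$. Its support therefore gains at most $CB_i\mu_i=Cq_i^{140}$ on the light cone in crossing the $i$th shell. For large $j$, it follows that
\begin{equation}\label{supp}
\operatorname{supp}u\subset\{s\ge-D\}\ \text{ for }t\le T_j,\qquad\operatorname{supp}u\subset\{s\ge-L\}\ \text{ for }t\le T_{j+1}.
\end{equation}
In particular, for $t\le T_{j+1}$ we may replace $m$ by $m_1+\dots+m_j$, and we shall do so. Put
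$$A=\frac{2q_-^{-1/2}}{\<r\>}+\frac{q^2}R\one_{t\le R+6B},\qquad A_*=q_-^{1/8}A,\qquad\mathcal P=P-G^{\alpha\beta}(\bm,\pa u)\pa_\alpha\pa_\beta .$$
On $[T_j,T_{j+1}]$ the support of $u$ meets only $O(\log R)$ of the sets $\mathcal A_l$. We restrict $A_*$ to these sets and their neighbors, and then
\begin{equation}\label{Asmall}
[A_*]\les q_-^{-3/8}\log R+q^3h\les q_-^{-1/4}.
\end{equation}

\begin{prop}\label{high}
Let $j$ be large and $T_j<T\le T_{j+1}$. Suppose that $u$ solves \eqref{pde} on $[0,T]$, that $\|\pa Su(T_j)\|\le q$, and that on $[T_j,T]$
\begin{equation}\label{boot}
|\pa u|\le A,\qquad\|Z^{\le k}\pa u\|\le q .
\end{equation}
Then on $[T_j,T]$ we have $|Z^{\le1}\pa u|\le A_*$, Lemma \ref{LE} applies to $\mathcal P$, and
\begin{equation}\label{top}
\|Z^{\le k}u\|_X\les\|Z^{\le k}\pa u(T_j)\|,\qquad\|Su\|_X\les q^C .
\end{equation}
Moreover, for $\zeta=|s|$ and for $\zeta=(s-2L)_+$,
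\begin{equation}\label{KS}
\|\zeta\nabla\pa u(t)\|\les q^C+\|\pa\Omega u(t)\|_{L^2(\zeta>0)} .
\end{equation}
\end{prop}

\begin{proof}
By \eqref{sob} and \eqref{boot}, $|Z^{\le k-3}\pa u|\les\Lambda^2q/\<r\>\le R^3A$. Along the flow of any one of the fields $Z$, the function $A$ changes by a bounded factor in unit time. The Landau--Kolmogorov inequality on this flow line gives $|Z\pa u|\les R^{3/(k-3)}A$. Since $q_-=R^{\sigma^2/5}$, we get $|Z^{\le1}\pa u|\le A_*$ if $k$ is large in terms of $\sigma$. By the equation, $|\pt^2u|\les A_*$ as well. In view of \eqref{Asmall}, Lemma \ref{LE} applies to $\mathcal P$.

Now let $|I|\le k$. The commutator of a field $Z$ with a field $\pa$ is a bounded constant multiple of a spatial derivative. So $\mathcal PZ^Iu$ is a sum of terms of two kinds. Those of the first kind are bounded multiples of $(Z^Jm)\,\nabla Z^{J'}u$, with $1\le|J|\le k+1$ and $|J'|\le k$. Their coefficients do not depend on $Q$. By \eqref{Zm}, they can be absorbed once $R_0$ is large in terms of $k$ and $b$.

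By \eqref{H}, the terms of the second kind are bounded by products of two or more factors $|Z^{I_i}\pa u|$. Here each $|I_i|\le k$, and $\sum|I_i|\le k+1$. If the sum equals $k+1$, then at least two of the $I_i$ are nonempty. Thus Lemma \ref{moser} applies with $f=(\pa u,Z\pa u)$ and $n=k-1$. It bounds the $Y$ norm of these terms by $C[A_*]\|Z^{\le k}u\|_X$, which can also be absorbed. This proves the first estimate in \eqref{top}.

For the scaling field, we have
$$\mathcal PSu=(Sm)\Delta u+b\nabla Sm\cdot\nabla u+O\big(A_*(|\pa Su|+|\nabla^{\le1}\pa u|)\big),$$
and $[\,|Sm|+|\nabla Sm|\,]\les q^{340}$. The second estimate in \eqref{top} follows from the first.

For \eqref{KS} we use the pointwise inequality of Klainerman--Sideris \cite{KS},
$$|s|\,(|\Delta u|+|\nabla\pt u|)\les|\pa u|+|\pa Su|+|\pa\Omega u|+t|\Box u| .$$
We have $\zeta\le|s|$ and $t\le|s|+r$. Since $|\nabla\zeta|\le1$, integration by parts gives $\|\zeta\nabla^2u\|\les\|\zeta\Delta u\|+\|\nabla u\|$. Therefore
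$$\|\zeta\nabla\pa u\|\les q^C+\|\pa\Omega u\|_{L^2(\zeta>0)}+\|r\Box u\|+\|\zeta\Box u\| .$$
The equation and \eqref{supp} show that $r|\Box u|\les q^C|\nabla^{\le1}\pa u|$, and that
$$\zeta|\Box u|\le\kappa\,\zeta\big(|\nabla\pa u|+|\pa u|/r\big)+Cq^2|\nabla^{\le1}\pa u| ,$$
where $\kappa$ is small when $R_0$ and $j$ are large. Here the second part of $A$ contributes only where $\zeta\le2R$. By Hardy's inequality, $\|\zeta\pa u/r\|\le2\|\zeta\nabla\pa u\|+2\|\pa u\|$. The term containing $\kappa$ can thus be absorbed.
\end{proof}

\section{Passage through a shell}\label{s4}

In this section we construct an approximate solution near the light cone, from its values on the sphere $r=R$. We use the coordinates $(r,s,\om)$, whose coordinate fields in $r$ and $s$ are $\pa_+$ and $\pa_s=\pt$. Throughout, $R\le r\le2R_+$ and $m=m_j$.

\begin{prop}\label{approx}
There is an integer $k_1$, depending only on $\sigma$, such that the following holds for large $j$. Let $W_*(s,\om)$ be smooth and supported in $-D\le s\le20L$. Suppose that, uniformly in $\om$,
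\begin{equation}\label{data}
\|\pa_s^l\Omega^\beta W_*\|_{L^2_s}+\|\pa_s^{l+1}\Omega^\beta W_*\|_{L^1_s}\les q^{1+|\beta|},\qquad l+|\beta|\le k_1 .
\end{equation}
Then there is a smooth function $U$ on $\{R\le r\le2R_+,\ s\le9L\}$, vanishing for $s\le-2L$, such that
\begin{enumerate}
\item[(i)] $r\pt U=W_*$ on $r=R$;
\item[(ii)] $|PU-Q(U)|\les R_+^{-100}$;
\item[(iii)] $r|\nabla^{\le3}\pa U|\les q$ everywhere, and $r|\nabla^{\le1}\pa U|\les q^{-1}$ for $r>R+4B$;
\item[(iv)] $\|\Omega(rU)\|_{L^2_s}+r\|\pa_+\Omega(rU)\|_{L^2_s}\les q^CL$, uniformly in $r$ and $\om$.
\end{enumerate}
\end{prop}

\subsection{Profiles}
Let $\mathcal S=\operatorname{supp}a_1\cup\operatorname{supp}a_2$, and put $\psi=\om_i$ near $\operatorname{supp}a_i$. A \emph{profile} is a real valued finite sum
$$f=\sum_nf_n(r,s,\om)e^{inN\psi},$$
in which $f_n$ is supported in $(r,\om)\in\mathcal S$ when $n\ne0$. We regard the coefficients as part of the profile, and we compute products and derivatives term by term. We write $\overline f=f_0$ for the mean and $\widetilde f=f-f_0$. Put
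$$\nu(r)=B^{-1}\ \text{ for }r\le R+4B,\qquad\nu(r)=r^{-1}\ \text{ for }r>R+4B .$$
Then $\int_R^{2R_+}\nu\,dr\les\log R$ and $\nu L\le h$.

For $\la=\la(r)>0$, the notation $f=\mathcal O(\la)$ means that for all $n,r,\om$,
\begin{equation}\label{Odef}
\big\|(1+e^{-s/D})\pa_+^p\pa_s^l\Omega^\beta f_n\big\|_{L^2(s\le s_*)}\les\la\,(D\nu)^pD^{|\beta|}.
\end{equation}
Here $s_*\in[9L,10L]$, and $p+l+|\beta|$ ranges up to some finite order. Each operation below controls its output to a given order in terms of its input to some higher order. The number of operations is bounded in terms of $\sigma$. We therefore suppress the orders, and let $k_1$ be the order required of $W_*$ at the start.

Since $H^1(\R)\subset L^\infty(\R)$, the bounds \eqref{Odef} also hold in $L^\infty_s$, and $\mathcal O(\la)\mathcal O(\la')=\mathcal O(\la\la')$. The operator $\pa_s^{-1}=\int_{-\infty}^s$ maps $\mathcal O(\la)$ to $\mathcal O(L\la)$. A rotation costs a factor $D$ on $\overline f$ and a factor $N$ on $\widetilde f$. In particular, Cartesian derivatives cost a bounded factor.

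For a constant $\la$, we say that
\begin{itemize}
\item $V$ is a \emph{wave of size} $\la$ if $\pa_s\overline V=\mathcal O(\la)$, $\overline V=\mathcal O(L\la)$ and $\widetilde V=\mathcal O(h\la)$;
\item $f$ is an \emph{error of size} $\la$ if $\overline f=\mathcal O(\nu\la)$ and $\widetilde f=\mathcal O(\nu\la/h)$.
\end{itemize}

\subsection{The linear equation}
A direct computation gives
\begin{equation}\label{M}
\mathcal MV:=rP(V/r)=2\pa_+\pa_sV-r^{-2}\Delta_\om V-m\pa_s^2V-\pa_+^2V+\mathcal EV,
\end{equation}
where
$$\mathcal EV=m(2\pa_+\pa_s-\pa_+^2-r^{-2}\Delta_\om)V-b(\pa_rm)(\pa_+-\pa_s-r^{-1})V-br^{-2}\nabla_\om m\cdot\nabla_\om V .$$
We invert the leading part of $-r^{-2}\Delta_\om$ on oscillating terms by
$$\mathcal If=\sum_{n\ne0}\frac{r^2f_n}{n^2N^2(1-\psi^2)}e^{inN\psi}.$$
The effective dispersion coefficient is
$$d(r,\om)=\frac12\overline{m\,\mathcal Im}=\sum_{i=1}^2\frac{r^2\mu^2a_i^2}{4N^2(1-\om_i^2)}\ge0,\qquad\tau(r,\om)=\int_R^rd(r',\om)\,dr' .$$
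By \eqref{rel} and the choice of the $a_i$,
\begin{equation}\label{tau}
|\pa_r^p\Omega^\beta d|\les DB^{-1-p},\qquad|\Omega^\beta\tau|\les D,\qquad\tau\gtrsim D\ \text{ for }r\ge R+3B .
\end{equation}

\begin{lem}\label{step}
Let $f$ be an error of size $\la$. Let $W=\overline W=\mathcal O(\la)$ solve
\begin{equation}\label{airy}
\pa_+W=d\,\pa_s^3W+\tfrac12\big(\overline f+\overline{m\,\pa_s^2\mathcal If}\big).
\end{equation}
Then $V=\pa_s^{-1}W+\mathcal I(f+m\pa_sW)$ is a wave of size $\la$, and $\mathcal MV-f$ is an error of size $q^{-20}\la$.
\end{lem}
\begin{proof}
On $\mathcal S$ we have $\nu/h=\mu/D$. By \eqref{rel}, it follows that $\mathcal If=\mathcal O(h\la/D)$ and $\mathcal I(m\pa_sW)=\mathcal O(h\la)$. So $V$ is a wave of size $\la$.

We first dispose of the minor terms. We have $\pa_+^2V=\mathcal O(D^2\nu^2L\la)$ and $r^{-2}\Delta_\om\overline V=\mathcal O(D^2r^{-2}L\la)$. Both are $\mathcal O(D^2h\nu\la)$, which is acceptable by \eqref{rel}. The term $\mathcal EV$ is supported in $\mathcal S$. Its largest part is
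$$r^{-2}\nabla_\om m\cdot\nabla_\om\overline V=\mathcal O(R^{-2}\mu NDL\la)=\mathcal O(q^CR^{-3/2}\la),$$
and its other parts are $\mathcal O(q^CR^{-2}\la)$. Finally,
$$-r^{-2}\Delta_\om\widetilde V=\widetilde f+m\pa_sW+\mathcal O(R^{-2}NDh\la),$$
with a remainder that is supported in $\mathcal S$ and is $\mathcal O(q^CR^{-3/2}\la)$. Since $\nu\ge R^{-1}$ on $\mathcal S$, these terms are acceptable too.

Modulo all of these terms, \eqref{M} gives
$$\mathcal MV-f=2\pa_+W-\overline f-m\pa_s^2\widetilde V+2\pa_+\pa_s\widetilde V .$$
The mean of the right side is $2\pa_+W-\overline f-\overline{m\pa_s^2\mathcal If}-2d\,\pa_s^3W$, which vanishes by \eqref{airy}. Its oscillating part is
$$\mathcal O(\mu h\la+D\nu h\la)=\mathcal O(D\nu\la)$$
on $\mathcal S$, and $D\le q^{-20}/h$.
\end{proof}

To solve \eqref{airy} we use the Airy group. It is unitary on $L^2_s$. Since $\operatorname{Re}(i\xi+D^{-1})^3\le D^{-3}$, it also satisfies Kato's weighted estimate \cite{Ka},
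$$\|e^{-s/D}e^{\tau\pa_s^3}w\|_{L^2_s}\le e^{\tau/D^3}\|e^{-s/D}w\|_{L^2_s},\qquad\tau\ge0 .$$
By \eqref{tau}, a rotation falling on $e^{\tau\pa_s^3}$ produces a factor $O(D)\pa_s^3$. Derivatives $\pa_+$ are read off from the equation, and each costs $D\nu$. Consequently
\begin{equation}\label{W0}
W^0=e^{\tau\pa_s^3}W_*=\mathcal O(q).
\end{equation}
If $f$ is an error of size $\la$, then the source in \eqref{airy} is $\mathcal O(\nu\la)$. We cut it off smoothly in $s$, at the price of lowering $s_*$ by a fixed small multiple of $L$. As $\tau$ is nondecreasing in $r$, Duhamel's formula then gives a solution of \eqref{airy} with
\begin{equation}\label{duh}
W|_{r=R}=0,\qquad W=\mathcal O(\la\log R).
\end{equation}

The gain in amplitude comes from the dispersive estimate for the Airy group:
$$\|e^{\tau\pa_s^3}w\|_{L^\infty}^3\les\|w\|_{L^2}^2\|\pa_se^{\tau\pa_s^3}w\|_{L^\infty}\les\tau^{-1/3}\|w\|_{L^2}^2\|\pa_sw\|_{L^1}.$$
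For $r\ge R+3B$ we have $\pa_+W^0=0$. By \eqref{data} and \eqref{tau}, we obtain there
\begin{equation}\label{gain}
|\pa_s^l\Omega^\beta W^0|\les qD^{-1/9}D^{|\beta|}\le q^{-3}D^{|\beta|}.
\end{equation}

\subsection{The nonlinear equation}
We now prove Proposition \ref{approx}. Put $J(V)=r\big(\pa(V/r),\nabla\pa(V/r)\big)$, and recall that $\nabla=\om(\pa_+-\pa_s)+r^{-1}\nabla_\om$. If $V$ is a wave of size $\la$, then
\begin{equation}\label{J}
J(V)=c_1(\om)\pa_s\overline V+c_2(\om)\pa_s^2\overline V+\mathcal O(Dh\la)=\mathcal O(\la),
\end{equation}
with fixed smooth functions $c_1,c_2$.

We replace $G$ and $F$ by their Taylor polynomials in $(\bm,\pa u)$ at the origin. For waves of size $q$, both arguments are $O(R^{-1/2})$. If the degree is large in terms of $\sigma$, this changes $Q(V/r)$ by $O(R_+^{-100})$. After this replacement $rQ(V/r)$ becomes a profile $\mathcal Q(V)$. It is a sum of terms of the form $r^{1-p}\bm^\alpha J(V)^p$ with $p\ge2$.

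Let $V^0$ be the wave of size $q$ given by Lemma \ref{step} with $f=0$ and $W=W^0$. For $r>R+4B$, \eqref{gain} and \eqref{J} show that $J(V^0)$ satisfies the unweighted $L^\infty_s$ version of \eqref{Odef} with $\la=q^{-3}$. For $r\le R+4B$, we have $r^{-1}\le h\nu$. We draw two conclusions.

First, $\mathcal Q(V^0)$ is $\mathcal O(h\nu q^2)$ for $r\le R+4B$ and $\mathcal O(\nu q^{-2})$ for $r>R+4B$. Hence $\mathcal MV^0-\mathcal Q(V^0)$ is an error of size $q^{-2}$.

Second, suppose that $V-V^0$ is a wave of size $q^{-1}$ and that $V'$ is a wave of size $\la\le q^{-1}$. Then $\mathcal Q(V+V')-\mathcal Q(V)$ is $\mathcal O(h\nu q\la)$ for $r\le R+4B$ and $\mathcal O(\nu q^{-1}\la)$ for $r>R+4B$. Hence it is an error of size $q^{-1}\la$.

We now iterate, starting from $V=V^0$. Suppose that $f=\mathcal Q(V)-\mathcal MV$ is an error of size $\la\le q^{-2}$. Then \eqref{duh} and Lemma \ref{step} give a wave $V'$ of size $\la\log R$, vanishing on $r=R$, for which $\mathcal MV'-f$ is an error of size $q^{-20}\la\log R$. It follows that $\mathcal M(V+V')-\mathcal Q(V+V')$ is an error of size $q^{-1}\la\log R\le q^{-1/2}\la$.

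Since $R_+=q^{5/\sigma^2}$, after a number of steps depending only on $\sigma$ the error has size $R_+^{-100}$. At every step, $V-V^0$ is a wave of size $q^{-1}$. We arrange that $s_*$ decreases from $10L$ to $9L$ in total, and we set
$$U=\chi(-s/L)V/r .$$

By the weight in \eqref{Odef}, the cutoff changes $V$ and its derivatives only by $O(R_+^2e^{-L/D})$. So (ii) holds. On $r=R$ we have $V=\pa_s^{-1}W_*$, which vanishes for $s\le-D$, and this gives (i). Property (iii) follows from \eqref{J} and \eqref{gain}. Finally, $\Omega\overline V=\mathcal O(qDL)$ and $\Omega\widetilde V=\mathcal O(qhN)$. Since $N\le L$ and $rD\nu\le q^C$, we obtain (iv). \qed

\section{Global existence}\label{s5}

We prove Theorem \ref{main}(c) by induction over the shells. Let $(\mathrm I_j)$ be the statement that the smooth solution exists on $[0,T_{j+1}]$, and that for $R_{j+1}/2\le t\le T_{j+1}$,
\begin{equation}\label{ind}
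\|Z_j^{\le k}\pa u\|\le q_j,\qquad\|\pa Su\|+\|\<s\>\nabla\pa u\|\le R_j,\qquad\<r\>|\pa u|\le q_j^{-1/2}.
\end{equation}
We use the standard local theory for \eqref{pde}; see \cite{So}. A smooth solution can be continued as long as $\pa u$ stays small in $L^\infty$ and bounded in $H^k$. On a fixed time interval, $\|\pa u\|_{H^k}\les\ep_0$ when $\ep_0$ is small. Hence for any given $j_0$, the statement $(\mathrm I_{j_0})$ holds if $\ep_0$ is small enough. It remains to show that $(\mathrm I_{j-1})$ implies $(\mathrm I_j)$ for all large $j$.

Assume $(\mathrm I_{j-1})$. Since $\Lambda_j\ge\Lambda_{j-1}$, the bounds \eqref{boot} hold strictly at time $T_j$. Suppose that they hold on $[T_j,T]$ for some $T\le T_{j+1}$. Proposition \ref{high} then gives
\begin{equation}\label{imp1}
\|Z^{\le k}u\|_X\les q_-,\qquad\|\pa Su\|+\|\<s\>\nabla\pa u\|\les q^C\Lambda\les q^CR^{1/2}.
\end{equation}
We shall prove that on $[T_j,T]$,
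\begin{equation}\label{imp2}
|\pa u|\le\frac{q^{-1/2}}{\<r\>}+\frac{q^{3/2}}R\one_{t\le R+5B}.
\end{equation}
These bounds strictly improve \eqref{boot}. By continuity, they then hold up to $T=T_{j+1}$, and they imply $(\mathrm I_j)$.

\subsection{The wave before the shell}
Define
$$W_*(s,\om)=\chi\big(s/(10L)\big)\,R\,(\pt u)(R+s,R\om).$$
By \eqref{supp}, it is supported in $-D\le s\le20L$. It involves only times in $[R/2,T_j]$, where $(\mathrm I_{j-1})$ is available. We check \eqref{data}.

Fix such an $s$ and let $t=R+s$. Take a radial cutoff $\phi$, equal to $1$ for $|r-R|\le\<s\>/4$ and to $0$ for $|r-R|\ge\<s\>/2$, with $|\pa_r^n\phi|\les\<s\>^{-n}$. By $(\mathrm I_{j-1})$,
$$\|\phi\nabla\pa u\|\les R_-\<s\>^{-1},\qquad\|Z_-^{\le k-1}(\phi\nabla\pa u)\|\les R_- .$$
We choose $k$ so large that $R^{(k_1+4)/(k-1)}\le R_-$, which is a condition depending only on $\sigma$. Then \eqref{interp} gives
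$$\|Z_-^{\le k_1+4}(\phi\nabla\pa u)\|\les R_-^2\<s\>^{-1}.$$
For $|I|\le k_1+1$, apply the first inequality in \eqref{sob} to $Z_-^I(\phi\nabla\pa u)$. Apply it also to $\phi_1Z_-^I\pa u$, where $\phi_1$ is a similar cutoff supported in $\{\phi=1\}$. Since $\Lambda_-\le R_-$, we obtain on $r=R$
$$R|Z_-^I\nabla\pa u|\les R_-^4\<s\>^{-1},\qquad R|Z_-^I\pa u|\les R_-^4\<s\>^{-1/2}.$$

Near $r=R$ we have $m=0$, and we use the equation to convert time derivatives into space derivatives. The nonlinear terms that arise have relative size at most $R_-^4\<s\>/R\le1$. Thus, for $l+|\beta|\le k_1$,
$$|\Omega^\beta W_*|\les R_-^{4+|\beta|}\<s\>^{-1/2},\qquad|\pa_s^{l+1}\Omega^\beta W_*|\les R_-^{4+|\beta|}\<s\>^{-1},$$
apart from the terms in which a derivative falls on $\chi$. Those terms are bounded by $CR_-^{4+|\beta|}L^{-1}$ on an interval of length $10L$. Since $R_-^4\log R\le q$, the estimate \eqref{data} follows.

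\subsection{The region near the light cone}
Let $U$ be given by Proposition \ref{approx}, and put $z=u-U$. We estimate $z$ in the region
$$\Sigma=\{R-2L\le t\le T,\quad r\ge R,\quad s\le9L-R^{1/2}\log t\}.$$
Both $u$ and $U$ vanish for $s\le-2L$. So $z$ has zero data at $t=R-2L$, and $r\sim t$ on its support. By (i), $\pt z=0$ on $r=R$. By (ii),
$$|\mathcal Pz|\les\big(|\pa u|+|\nabla^{\le1}\pa U|\big)|\pa z|+R_+^{-100}.$$

The characteristic speeds of $\mathcal P$ in this region are at most $1+q^C/t$. The remaining boundary of $\Sigma$ moves outward with speed $1+R^{1/2}/t$. Hence the energy flux through it has the favorable sign. The coefficient in Gronwall's inequality satisfies
$$\int\sup_{\Sigma\cap\{s\ge-2L\}}\big(|\nabla m|+|\pa^{\le1}\pa u|+|\nabla^{\le1}\pa U|\big)\,dt\les1 ,$$
where the supremum is taken at fixed time. Indeed, $|\nabla m|\le q^CR^{-3/2}$, and it contributes only for $t\le2R$. For $U$ we use (iii). For $u$ we use \eqref{Asmall} when $t\ge T_j$. When $t\le T_j$, we use $|\pa^{\le1}\pa u|\les q/R$, which follows from \eqref{sob} and $(\mathrm I_{j-1})$.

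The energy inequality now gives $\|\pa z(t)\|_{L^2(s\le8L)}\les R_+^{-97}$ for $T_j\le t\le T$. On the same set, $\|\pa z(t)\|_{H^3}\les R$ by \eqref{boot} and (iii). We interpolate, and then integrate in $r$ to recover $z$ itself. This yields
\begin{equation}\label{close}
|z|+|\nabla^{\le1}\pa z|\les R_+^{-10}\qquad\text{for }s\le6L,\quad T_j\le t\le T .
\end{equation}
If $s\le6L$ and $r\le R+4B$, then $t\le R+5B$. Therefore \eqref{close} and (iii) prove \eqref{imp2} for $s\le6L$.

\subsection{The region behind the light cone}
We claim that on $[T_j,T]$,
\begin{equation}\label{rot}
\|\pa\Omega u(t)\|_{L^2(s\ge2L)}\les q^C .
\end{equation}
This improves the bound from \eqref{imp1} by a factor of about $R^{1/2}$.

Let $\phi=1-\chi(s/L)$, $v=\phi\,\Omega u$ and $\mathcal T=\{L\le s\le2L\}$. By \eqref{supp} and Poincar\'e's inequality in the radial variable,
$$\|\pa v(T_j)\|\les\|\pa\Omega u(T_j)\|\les\Lambda_-q_-\le q .$$
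Commuting $\Omega$ with the equation gives
$$\mathcal P\Omega u=(\Omega m)\Delta u+b\nabla\Omega m\cdot\nabla u+O\big(A_*(|\pa\Omega u|+|\nabla^{\le1}\pa u|)\big).$$
We also have $[\Box,\phi]f=2(\pa_s\phi)r^{-1}\pa_+(rf)$, and $|m|+|\nabla m|+A_*\les q^C/t$ on $\mathcal T$. Hence
$$|\mathcal Pv|\les A_*|\pa v|+f_1+f_2+f_3,$$
where
\begin{align*}
f_1&=\big(A_*+|\nabla\Omega m|+|\Omega(m-m_j)|\big)|\nabla^{\le1}\pa u|,\\
f_2&=\phi\,|\Omega m_j|\,|\Delta u|,\\
f_3&=\one_{\mathcal T}L^{-1}\Big(r^{-1}|\pa_+\Omega(ru)|+q^Ct^{-1}(|\Omega u|+|\pa\Omega u|)\Big).
\end{align*}

For $f_1$, note that $[\nabla\Omega m_i]\les\mu_iN_i^2=q_i^{580}$ for $i\le j$. For $i<j$ we also have $[\Omega m_i]\les q_i^{410}R_i^{1/2}\le R_i$. Thus $\|f_1\|_Y\les q^C$ by \eqref{imp1}.

On the support of $f_2$ we have $s\ge L$ and $r\le2R$, so $t\les q^Cs$. Moreover $|\Omega m_j|\les q^CR^{-1/2}$. By \eqref{imp1},
$$\|f_2(t)\|\les q^CR^{-1/2}t^{-1}\|s\nabla\pa u(t)\|\les q^Ct^{-1}.$$

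In $f_3$, the last term has $L^2_x$ norm at most $q^C/t$, because $\|\pa\Omega u\|\les q\Lambda\le L$. In the other two terms we may replace $u$ by $U$, by \eqref{close}. Since $dx\,dt=r^2dr\,ds\,d\om$, property (iv) bounds their space-time $L^2$ norm over $t\sim t_1$ by $q^Ct_1^{-1/2}$. Their $L^1L^2$ norm over that interval is therefore at most $q^C$.

There are $O(\log R)$ dyadic time intervals, so $\|f_2+f_3\|_{L^1L^2}\les q^C$. Lemma \ref{LE} and \eqref{Asmall} now give $\|v\|_X\les q^C$, which proves \eqref{rot}.

We insert \eqref{rot} into \eqref{KS} with $\zeta=(s-2L)_+$ and obtain
$$\|\nabla\pa u(t)\|_{L^2(s\ge3L)}\les q^CL^{-1}\les q^CR^{-1}.$$
It follows that $f=\big(1-\chi(s/(3L))\big)\pa u$ satisfies the hypothesis of Lemma \ref{inner} with $M\les q^C$. Here $\|\Omega f\|$ is controlled by \eqref{rot}, and $\|\nabla^{\le1}\Omega^{\le4}f\|\les q\Lambda^4\le q^CR^2$ by \eqref{boot}. We conclude that
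$$\<r\>|\pa u|\les q^CR^{-1/16}\le q^{-1}\qquad\text{for }s\ge6L .$$
This completes the proof of \eqref{imp2}. Hence $(\mathrm I_j)$ holds for all large $j$, and the solution is global.

\subsection{Scattering}
By \eqref{top}, there is a constant $C_1$ such that $\|Z_j^{\le k}u\|_X\les C_1^j$ on $[T_j,T_{j+1}]$. By \eqref{Asmall}, the $Y$ norm of $Q(u)$ on this interval is $O(C_1^jq_{j-1}^{-1/4})$. These numbers are summable, since $q_j$ grows doubly exponentially. Thus $\|Q(u)\|_Y<\infty$ on $[0,\infty)$, and $\|u\|_X<\infty$ by Theorem \ref{main}(b).

Let $u^j$ solve $Pu^j=0$ with the same data as $u$ at time $T_j$. By Lemma \ref{LE},
$$\sup_{t\ge T_j}\|\pa(u-u^j)(t)\|\to0\qquad\text{as }j\to\infty .$$
The linear flow conserves $\int(1+m)^{b-1}\big(|v_t|^2+(1+m)|\nabla v|^2\big)dx$. So $u^j$ is a Cauchy sequence in the energy norm, and its limit is the required solution $u_+$. This completes the proof of Theorem \ref{main}. \qed

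\subsection{Proof of Corollary \ref{coreuler}}
An irrotational velocity field supported in a ball is the gradient of a function supported in the same ball. We look for a solution of \eqref{euler} in the form
$$v=\nabla u,\qquad\varrho^{\gamma-1}=1+m-(\gamma-1)\big(u_t+\tfrac12|\nabla u|^2\big).$$
The momentum equation then holds identically. With $b=1/(\gamma-1)$, the continuity equation becomes
$$Pu=-2\nabla u\cdot\nabla u_t-\sum_{i,l}\pa_iu\,\pa_lu\,\pa_i\pa_lu-(\gamma-1)\big(u_t+\tfrac12|\nabla u|^2\big)\Delta u .$$
This equation satisfies \eqref{H}, and its data are small and compactly supported, so Theorem \ref{main} applies. The density remains positive, because the proof above keeps $\pa u$ uniformly small. \qed

\section{Blow up for short range perturbations}\label{s6}

We prove Theorem \ref{blow} by the test function method of Zhou--Han \cite{ZH}; see also \cite{LW}. The only additional point is a barrier construction for the test function. We may assume that $\delta<1$.

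Write $P=\pt^2-\mathcal L$. The operator $\mathcal L$ is symmetric with respect to the measure $dw=(1+m)^{b-1}dx$. Choose smooth functions $\varphi_-\le\varphi_+$ with $\varphi_\pm=r^{-1}e^r(1\pm r^{-\delta/2})$ for large $r$. Then
$$(\mathcal L-1)\varphi_\pm=r^{-1}e^r\big(\mp\delta r^{-1-\delta/2}+O(r^{-1-\delta})\big).$$
So for a large constant $c$, the function $\varphi_++c$ is a positive supersolution of $\mathcal L\varphi=\varphi$ on $\R^3$, and $\varphi_--c$ is a subsolution. We solve the Dirichlet problem on large balls with boundary values $\varphi_++c$, and pass to the limit along a subsequence. This gives a solution with $\max(0,\varphi_--c)\le\varphi\le\varphi_++c$. By the strong maximum principle, $0<\varphi\les\<r\>^{-1}e^r$.

Since $\sup_\om|m|$ is integrable in $r$, the solution $u$ is supported in $\{r\le t+C\}$. Put $\Psi=e^{-t}\varphi$, so that $\int_{r\le t+C}\Psi\,dw\les1+t$, and define
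$$I_0=\int u\Psi\,dw,\qquad I_1=\int u_t\Psi\,dw,\qquad I_2=\int u_t^2\Psi\,dw .$$
Then $I_0'=I_1-I_0$ and $I_1'=I_0-I_1+I_2$. Hence $(I_1-I_0)'+2(I_1-I_0)=I_2\ge0$, and so $I_1\ge I_0$. The function $y=I_0+I_1$ satisfies $y'=I_2$, $y(0)\gtrsim\ep$ and $y\le2I_1$. By the Cauchy--Schwarz inequality,
$$y'\gtrsim\frac{I_1^2}{1+t}\gtrsim\frac{y^2}{1+t}.$$
Therefore $y$ cannot remain finite beyond the time $\exp(C/\ep)$. \qed

\end{document}
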